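# Moduli spaces of non-ruled varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a moduli space of non-ruled polarized manifolds is a scheme with quasi-projective normalization, provided the maximal rationally connected fibration has fibers of dimension at most 2 or has a K-polystable Fano manifold as its generic fiber. When the fibers have dimension at most 2, ruledness is exactly the condition under which non-quasi-projective normal moduli spaces occur.

&nbsp;

By a theorem of Matsusaka and Mumford [MM64], a family of polarized manifolds has at most one smooth, non-ruled limit. Non-ruled polarized manifolds therefore have separated moduli spaces, which are algebraic spaces [KeM97]. One would like to know if they are quasi-projective.

Viehweg [Vie95] proved this when the canonical class is semi-ample; see [Jia26] for a singular version, up to normalization. The assertion of [ST04] that separatedness suffices was disproved by Kollár [Kol06]. His examples are ruled, and he asks what happens for varieties that are not uniruled.

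Between these two classes lie the varieties that are uniruled but not ruled. They are the main subject of this note. Their canonical class is not pseudo-effective, so the usual positivity theorems do not apply. Some of them are $\mathbb P^1$-bundles and differ from ruled varieties only by a Brauer class.

We work over $\mathbb C$. Algebraic spaces are separated and of finite type. A *polarized family* $(X/S,L)$ is a smooth proper morphism $f:X\to S$ with connected fibers, together with an $f$-ample line bundle $L$. It is *finite-to-one* if each isomorphism class of $(X_s,L_s)$ occurs for only finitely many $s$.

A smooth projective variety $V$ has a maximal rationally connected (MRC) fibration $V\supset V^0\to W$, which is smooth and proper [Kol96, IV.5]. Let $F(V)$ be its generic fiber, a variety over $\mathbb C(W)$, and set $r(V)=\dim F(V)$.

**Theorem 1.** *Let $(X/S,L)$ be a finite-to-one polarized family and $\Sigma\subset S$ a finite set. Assume that, for every $s\in\Sigma$, the fiber $X_s$ is not ruled and either*

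(1.1) *$r(X_s)\le 2$, or*

(1.2) *$F(X_s)$ is geometrically a K-polystable Fano manifold.*

*Then $\Sigma$ is contained in an open affine subscheme of $S$.*

There is no restriction on the dimension, on the base of the MRC fibration, on its special fibers or on the polarization.

**Corollary 2.** *Let $U\subset \operatorname{Hilb}(\mathbb P^N)$ be a $\operatorname{PGL}(N+1)$-invariant subscheme of finite type, parametrizing non-ruled manifolds that are embedded by complete linear systems and satisfy* (1.1) *or* (1.2). *Then $U/\operatorname{PGL}(N+1)$ is a scheme, each of its finite subsets has an affine neighborhood, and its normalization is quasi-projective.*

The case $r=0$ is the one asked about in [Kol06], and it is the simplest one below. In the uniruled range we find the precise dividing line.

**Corollary 3.** *Let $V$ be a smooth projective variety with $\dim V\geq 2$ and $r(V)\le 2$; for instance, a threefold that is not rationally connected. The following are equivalent.*

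(3.1) *$V$ is not ruled.*

(3.2) *If $S$ is normal and carries a finite-to-one polarized family whose fibers are birational to $V$, then $S$ is quasi-projective.*

I do not know whether Theorem 1 holds for every non-ruled variety, or whether the normalization is needed in Corollary 2.

The proof has two steps. In Sections 3 and 4 we show that, for *any* polarized family, the bases of the MRC fibrations can be placed in a fixed projective space after a finite base change. In Section 5 we treat the fibers. A non-ruled fiber has no $\mathbb G_m$-action over its field of definition. By a theorem of Kempf, every divisor defined over that field is then semistable.

Several ideas have earlier sources. Polarized varieties are studied through stable pairs in [KX20] and [Bir26]. The comparison of tensors on a variety and on its MRC base goes back to Campana [Cam95]. For modules over a division algebra on a fixed variety, the fact that stability is automatic is used in [HS05].

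## 1. First examples

**4** (Uniruled varieties that are not ruled). Every ruling of $V$ is contracted by the MRC fibration. Thus $V$ is ruled if and only if $F(V)$ is ruled over $K=\mathbb C(W)$, that is, $K$-birational to some $Y\times\mathbb P^1$.

Take any fibration over a non-uniruled base whose generic fiber is a conic without points, or a cubic surface of Picard number 1 (cf. [Isk96]). Every smooth projective model of the total space is uniruled and is covered by Theorem 1.

We use repeatedly that a $K$-variety with a nontrivial action of $\mathbb G_a$ or $\mathbb G_m$, defined over $K$, is ruled over $K$.

**5** (Ruled varieties). Here we prove that (3.2) fails for every ruled $V$ of dimension at least 2, as suggested by a remark in [Kol06]. The base is a non-projective small resolution of the Segre cubic; see [BS83] and [Fin87].

Let $\mathcal T$ be the set of 10 triangles of the 6-vertex triangulation of $\mathbb{RP}^2$. Its symmetry group $A_5$ is transitive on the vertices. Call $I\subset\{1,\dots,6\}$ *small* if $|I|\le2$ or $I\in\mathcal T$. Subsets of small sets are small, and exactly one of $I$ and its complement is small.

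Let $U\subset(\mathbb P^1)^6$ consist of the configurations in which every set of coinciding points is small. Each of them has at least 3 distinct points. Hence $S=U/\operatorname{PGL}(2)$ is covered by open subsets of $(\mathbb P^1)^3$.

To see that $S$ is separated and proper, take 6 distinct points over a discretely valued field. Their limits with at least 3 distinct points correspond to the components of the stable limit. Orient each edge of its dual tree away from the small side. No vertex has two outgoing edges, since two disjoint sets cannot both be non-small. So the tree has a unique sink, and there is a unique limit in $S$.

Suppose that $S$ is projective. The product of the $A_5$-translates of a very ample bundle is very ample, and it pulls back to some $\mathcal O(a,\dots,a)$ on $U$. Its sections extend to invariant sections on $(\mathbb P^1)^6$, since the complement of $U$ has codimension 2. Say $\{1,2,3\}\in\mathcal T$. On the configurations $(\infty,\infty,\infty,x,y,z)$, an invariant section is a polynomial in $x,y,z$ that is invariant under scaling, hence constant. These configurations form a curve in $S$, a contradiction.

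Now let $V$ be birational to $Y\times\mathbb P^1$, with $Y$ smooth and projective, and fix distinct points $y_1,\dots,y_6\in Y$. Over $S$ there is a universal $\mathbb P^1$-bundle $\mathcal C$ with sections $p_i$. Let $X$ be the blow up of $Y\times\mathcal C$ along the 6 disjoint sections $(y_i,p_i)$, with any relatively ample $L$.

If this family is not finite-to-one, then it becomes trivial over a smooth curve $T$ with a nonconstant map to $S$. We may assume that $\mathcal C_T$ is trivial as well. The exceptional divisors are rigid, so the trivialization preserves them. It thus descends to a family of elements of $\operatorname{Aut}^0(Y\times\mathbb P^1)=\operatorname{Aut}^0(Y)\times\operatorname{PGL}(2)$ carrying one of the configurations to all the others. Then $T\to S$ is constant, a contradiction.

## 2. Rigidifying projective bundles

For a vector bundle $\mathcal G$ we write $\mathbb P(\mathcal G)=\operatorname{Proj}\operatorname{Sym}\mathcal G$, and $|\mathcal G|$ for the bundle of lines in $\mathcal G$.

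**6** (Reductions). A *reduction* of $(S,\Sigma)$ is a sequence of the following operations.

(6.1) Replace $S$ by a neighborhood of $\Sigma$.

(6.2) Take a finite surjection $S'\to S$, and replace $(S,\Sigma)$ by $S'$ and the preimage $\Sigma'$ of $\Sigma$.

It is enough to prove Theorem 1 after a reduction. Indeed, if every finite subset of $S'$ has an affine neighborhood, then the same holds for $S$ [Kol12, Cor. 48]. If we know only that $\Sigma'$ has an affine neighborhood $S''$, we first remove the image of $S'\setminus S''$ from $S$.

Every algebraic space has a finite cover by a scheme [LMB00, 16.6]. We normalize it and treat its components one at a time. So *from now on $S$ is a normal variety*, and reductions are taken among normal varieties.

Our aim is to make $|f_*L^d|$ trivial for some $d\gg1$. Then $X\subset\mathbb P^N\times S$, and the induced morphism $S\to\operatorname{Hilb}(\mathbb P^N)$ has finite fibers, because $L_s^d$ has only finitely many $d$th roots. Hence $S$ is quasi-projective, and Theorem 1 follows.

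**Lemma 7.** *Let $P=|\mathcal G|$, and let $g:P\to\mathbb P^M$ be a morphism that is nonconstant on $P_s$ for every $s\in\Sigma$. Then $P$ becomes trivial after a reduction.*

*Proof.* Write $P_s\cong\mathbb P^a$. The map $g$ is finite on $P_s$ and on the nearby fibers. Choose successively general linear subspaces $\Pi_0,\dots,\Pi_{a+1}\subset\mathbb P^M$ of codimension $a$. Near $\Sigma$, each $g^{-1}(\Pi_i)$ is finite and surjective over $S$. For $s\in\Sigma$, it misses every proper linear subspace of $P_s$ spanned by points of the earlier $g^{-1}(\Pi_j)$.

Let $S'$ be the normalization of a dominant component of the fiber product of the $g^{-1}(\Pi_i)$. Near $\Sigma'$ we have $a+2$ sections in general position, and they trivialize $P$. ∎

**8** (Chow forms). Let $T$ be a normal variety, and let $Z\subset\mathbb P(\mathcal H)$ be closed and flat over $T$, with integral fibers of dimension $k\geq1$. Let $U\subset Z$ be an open set that is smooth and surjective over $T$. Let $D\subset U$ be a nonzero effective Cartier divisor containing no fiber.

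Every component of the closure $\bar D$ dominates $T$, and the fibers of $\bar D$ have dimension $k-1$. By [Kol96, I.3.17 and I.3.21], $\bar D$ is a family of cycles, say of degree $c$. Their Chow forms give a section
$$\operatorname{ch}:T\to\bigl|(\operatorname{Sym}^c\mathcal H^*)^{\otimes k}\bigr|.$$
Since $D$ is flat over $T$, the cycle $\operatorname{ch}(t)$ agrees with $D_t$ on $U_t$.

We apply this to maps as well. Given a morphism $\varphi:U\to\mathbb P^M$, consider the *incidence divisor*
$$\{(u,H):\varphi(u)\in H\}\subset U\times\check{\mathbb P}^M\subset Z\times\check{\mathbb P}^M,$$
with the Segre embedding. Its Chow form at $t$ determines the rational map $\varphi_t:Z_t\dashrightarrow\mathbb P^M$.

**Lemma 9.** *Let $Z\subset\mathbb P^N\times S$ be closed and flat over $S$, with integral fibers. Let $W\subset Z$ be open, smooth and surjective over $S$, and let $\eta_s$ be the generic point of $W_s$. Let $P=|\mathcal G|$, and let*
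$$W\times_SP\supset V\xrightarrow{\ \varphi\ }\mathbb P^M$$
*be a morphism on an open subset. Assume the following for every $s\in\Sigma$.*

(9.1) *$V$ contains $(\eta_s,p)$ for every $p\in P_s(\mathbb C)$.*

(9.2) *The point $\varphi(\eta_s,p)\in\mathbb P^M(\mathbb C(W_s))$ is not independent of $p$.*

*Then $P$ becomes trivial after a reduction.*

*Proof.* The image of $V$ in $P$ is open and $P\to S$ is proper. So we can shrink $S$ to make $V\to P$ surjective. Apply (8) over $T=P$ to the incidence divisor of $\varphi$. The ambient bundle is trivial, so $\operatorname{ch}$ maps $P$ to a fixed projective space. It is nonconstant on $P_s$ by (9.2). Now use (7). ∎

## 3. Pluricanonical forms on the MRC base

In this section and the next, $(X/S,L)$ is an arbitrary polarized family. The first lemma is essentially well known.

**Lemma 10.** *The number $r=r(X_s)$ is independent of $s$. There are an open set $X^0\subset X$ and a smooth proper $S$-morphism $\pi:X^0\to W$ such that every $\pi_s$ is the MRC fibration of $X_s$. Here $W\to S$ is smooth and surjective with irreducible fibers, and there is an immersion $j:W\to\mathbb P(\mathcal G)$ for some vector bundle $\mathcal G$ on $S$.*

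*Proof.* Let $H_i\subset\operatorname{Hilb}(X/S)$ be the open set of smooth, rationally connected subvarieties $F$ of dimension $i$ with trivial normal bundle. Since $H^1(F,\mathcal O_F)=0$, the scheme $H_i$ is smooth over $S$ and its universal family is étale over $X$.

A chain of rational curves through a very general point of $X_s$ lies in an MRC fiber. Thus $r(X_s)$ is the largest $i$ such that $(H_i)_s\neq\emptyset$. Let $r$ be the maximum over all $s$. Through every point of every $X_s$ passes a limit of members of $H_r$. It has dimension $r$ and is rationally chain connected [Kol96, IV.3.5.2]. So $r(X_s)=r$.

Set $W=H_r$. Its universal family is étale over $X$, and one-to-one over very general points of each $X_s$. It is therefore an open subset of $X$. In particular $W$ is irreducible, and $j$ comes from Grothendieck's embedding of the Hilbert scheme. ∎

By [GHS03], the $W_s$ are not uniruled. We are free to replace $W$ by an open subset that meets the fibers over $\Sigma$, shrinking $S$ and $X^0$ accordingly.

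**11** (Notation). Assume that $k=\dim W_s\ge1$. Fix any $S$-immersion $j:W\to\mathbb P(\mathcal G)$ and an integer $e\geq 2$. Set
$$A=j^*\mathcal O(1)\quad\text{and}\quad N=eK_{W/S}+A.$$
We use the same letters on any smooth compactification of a fiber of $W$ to which $j$ extends.

Let $T$ be a normal integral $S$-scheme with generic point $\xi$. Define $R_m(T)\subset H^0(W_T,mN)$ to consist of those sections whose restriction to $W_\xi$ is regular on such a compactification of $W_\xi$. This does not depend on the compactification. On the open subsets of $S$ we get a sheaf $\mathcal R_m$, and $\bigoplus_m\mathcal R_m$ is a sheaf of algebras.

An *arc* at $s$ is a morphism $\gamma:(C,0)\to(S,s)$ from a smooth pointed curve, which we shrink at will. Set
$$\Lambda_m^\gamma=R_m(\operatorname{Spec}\mathcal O_{C,0})\quad\text{and}\quad R_m^\gamma=\Lambda^\gamma_m\otimes\mathbb C\subset H^0(W_s,mN).$$

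Our task is to show that $R_m^\gamma$ is the same for all general arcs. Fix $s\in\Sigma$ and a smooth compactification $B\supset W_s$ to which $j$ extends. The next lemma is the place where the smoothness of $X/S$ is used.

**Lemma 12.** *There is an effective divisor $E$ on $B$, independent of $e$, $m$ and $\gamma$, such that*
$$R_m^\gamma\subset H^0\bigl(B,m(N+E)\bigr).$$

*Proof.* Shrink $S$ to an affine neighborhood of $s$ on which $\mathcal G$ has a basis $\sigma_0,\dots,\sigma_a$, with $\sigma_0$ not identically zero on any fiber of $W$. The functions $\pi^*(\sigma_i/\sigma_0)$ are regular at the generic point of $X_s$. Hence, for some $b$, there is a section $\tau$ of $L^b$, nonzero on $X_s$, such that every $\tau\cdot\pi^*(\sigma_i/\sigma_0)$ is regular on $X$. We may assume that $\tau$ is nonzero on every fiber. We claim that, for every $T$ and $u\in R_m(T)$,
$$\tau^m\,\pi^*(u/\sigma_0^m)\in H^0\bigl(X_T,(\Omega^k_{X_T/T})^{\otimes em}\otimes L^{bm}\bigr).\tag{12.1}$$

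This can be checked at points of codimension 1. The vertical ones lie in $X^0_T\cap(\sigma_0\ne0)$, where the claim is clear. At a horizontal one, the rational map from $X_\xi$ to the compactification of $W_\xi$ is defined. Some $\sigma_i$ generates $A$ at the image, so $u/\sigma_i^m$ is a regular form there. Our tensor is the product of its pull-back and $(\tau\cdot\pi^*(\sigma_i/\sigma_0))^m$. This proves (12.1).

Take a resolution $X'\to X_s$ with a morphism $\pi':X'\to B$. Let $E_i$ be the prime divisors of $B\setminus W_s$. By [GHS03], $\pi'$ has a section over a general complete intersection curve. Hence $\pi'^*E_i$ has a component $E_i'$ of multiplicity 1 that dominates $E_i$. At the generic point of $E_i'$ the map $\pi'$ is smooth, so pulling back preserves the order of a pluricanonical form.

Let $u\in R_m^\gamma$. Restricting (12.1) to $X_s$ and pulling it back to $X'$ gives
$$\operatorname{ord}_{E_i}(u/\sigma_0^m)\geq-m\operatorname{ord}_{E_i'}(\tau).$$
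Since $\sigma_0$ is regular on $B$, we can take $E=\sum_i\operatorname{ord}_{E_i'}(\tau)E_i$. ∎

From now on, choose $e$ so large that, for every $s\in\Sigma$,
$$\operatorname{mult}_x(H+E)<e\quad\text{for all }H\in|A|\text{ on }B\text{ and all }x\in B.$$
Then $\frac1e(H+E)$ has coefficients less than 1, and every exceptional divisor has positive discrepancy with respect to $(B,\frac1e(H+E))$; cf. [Kol97, 3.14.1].

**Proposition 13.** *For every arc $\gamma$ at $s\in\Sigma$ the following hold.*

(13.1) *The algebra $\bigoplus_m\Lambda_m^\gamma$ is finitely generated. The special fiber $Y=\operatorname{Proj}\bigoplus_m R_m^\gamma$ of $\mathcal Y=\operatorname{Proj}\bigoplus_m\Lambda^\gamma_m$ is normal, and the natural map $W_s\dashrightarrow Y$ is birational.*

(13.2) *Let $\sigma$ be a section of $\gamma^*\mathcal G$ that is nonzero on $W_s$, and $D_\sigma$ its divisor on $\mathcal Y$. Then $(\mathcal Y,Y+\frac1eD_\sigma)$ is plt and $K_{\mathcal Y}+\frac1eD_\sigma$ is ample.*

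(13.3) *For every $m\geq1$ there is a divisor $0\le E'\le mE$ such that $R_m^\gamma=H^0(B,mN+E')$.*

*Proof.* Choose a smooth $\mathcal B\supset W_C$, projective over $C$, to which $j$ extends and whose reduced special fiber $G$ has simple normal crossings. The divisor $N$ extends to $\mathcal B$ as $e(K_{\mathcal B}+G)+A$. If $H$ is a general member of the free linear system $|A|$, then $(\mathcal B,G+\frac1eH)$ is dlt.

The generic fiber is not uniruled, so its canonical class is pseudo-effective [BDPP13]. Thus $N$ is big over $C$. Subtracting a small multiple of the special fiber makes the pair klt. By [BCHM10], an $N$-MMP over $C$ therefore ends with a $\mathbb Q$-factorial dlt pair $(\mathcal B',G'+\frac1eH')$ on which the transform $N'$ of $N$ is semi-ample and big. The sections of $mN$ and $mN'$ agree for every $m\geq 0$.

Divisors contracted by the MMP are uniruled [Kaw91]. So $W_s$ survives as a component $B'$ of $G'$, and $B'$ is normal. For $\sigma$ as in (13.2), let $D'_\sigma$ and $H_\sigma$ be its divisors on $\mathcal B'$ and on $B$. Adjunction gives
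$$\bigl(K_{\mathcal B'}+G'+\tfrac1eD'_\sigma\bigr)|_{B'}=K_{B'}+\Theta_\sigma\quad\text{with }\Theta_\sigma\ge0.$$

For sufficiently divisible $m$, the sections of $mN'$ generate it. Hence $em(K_{B'}+\Theta_\sigma)$ is generated by forms $u/\sigma^m$ with $u\in R_m^\gamma$. By (12), these forms are sections of $em(K_B+\frac1e(H_\sigma+E))$. Comparing their orders along any divisorial valuation $v$ of $\mathbb C(W_s)$, we get an inequality of discrepancies
$$a(v,B',\Theta_\sigma)\ \ge\ a\bigl(v,B,\tfrac1e(H_\sigma+E)\bigr).$$
By the choice of $e$, the pair $(B',\Theta_\sigma)$ is klt and every prime divisor of $B'$ is a divisor on $B$.

If another component of $G'$ met $B'$, the intersection would appear in $\Theta_\sigma$ with coefficient at least 1 [Kol13, 4.16]. Since the special fiber is connected, it equals $B'$. It follows that $\Lambda_m^\gamma$ is the module of sections of $mN'$ over $\mathcal O_{C,0}$, and $\mathcal Y$ is the ample model of $N'$. By inversion of adjunction [KM98, 5.50], $(\mathcal B',B'+\frac1eD'_\sigma)$ is plt. The birational morphism $\mathcal B'\to\mathcal Y$ is crepant for this pair and does not contract $B'$. This proves (13.1) and (13.2).

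Next, $(\mathcal B',\frac1eH')$ is klt and
$$mN'-B'-\bigl(K_{\mathcal B'}+\tfrac1eH'\bigr)\sim_{\mathbb Q}\bigl(m-\tfrac1e\bigr)N'$$
is nef and big over $C$. Kawamata–Viehweg vanishing gives
$$R_m^\gamma=H^0(B',\mathcal N),\quad\text{where }\mathcal N=\mathcal O_{\mathcal B'}(mN')\otimes\mathcal O_{B'}.$$
The sheaf $\mathcal O_{\mathcal B'}(mN')$ is Cohen–Macaulay [KM98, 5.25], so $\mathcal N$ is reflexive of rank 1. Thus $R_m^\gamma$ is defined by one condition on the order along each prime divisor $Q\subset B'$.

View $Q$ as a divisor on $B$, and choose $\sigma$ generating $A$ at its generic point. There $\mathcal B'$ is smooth, since $B'$ is a normal Cartier divisor. The product of $\sigma^m$ and a generator of $em(K_{\mathcal B'}+B')$ is a local section of $mN'$, and it restricts to a generator of $\mathcal O_B(mN)$ at $Q$. So the condition along $Q$ is satisfied by every section of $mN$ that is regular along $Q$ on $B$.

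Inside $H^0(B,m(N+E))$, the conditions can therefore only lower the allowed pole orders along the components of $E$, and not below 0. This is (13.3). ∎

**Corollary 14.** *For every $m$, the sheaf $\mathcal R_m$ is locally free near $\Sigma$. There is a dense open set $S_m\subset S$ such that restriction to $W_s$ gives $\mathcal R_m\otimes k(s)\cong R_m^\gamma$ for every arc $\gamma$ at $s\in\Sigma$ that meets $S_m$.*

*Proof.* Work near $s$, with the notation of the proof of (12). Choose $b'\gg1$ such that
$$\mathcal F=f_*\bigl((\Omega^k_{X/S})^{\otimes em}\otimes L^{bm+b'}\bigr)$$
is locally free and commutes with base change. Choose also a section $\rho$ of $L^{b'}$ that is nonzero on every fiber. By (12.1), the formula $\iota(u)=\rho\,\tau^m\pi^*(u/\sigma_0^m)$ embeds $R_m(T)$ into $H^0(T,\mathcal F_T)$. The image is saturated, because $u$ and $\iota(u)$ have the same order along vertical divisors.

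By generic smoothness and base change, the spaces $\iota(R_m(t))$ form a subbundle of $\mathcal F$ over a dense open set $S_m$. Let $\Gamma$ be the closure of the corresponding section of the Grassmann bundle of $\mathcal F$. Every point of $\Gamma_s$ is a limit along an arc $\gamma$ meeting $S_m$, so it equals $\iota(R_m^\gamma)$. By (13.3), $\Gamma_s$ is finite. Since $S$ is normal, $\Gamma\to S$ is an isomorphism near $s$. The resulting subbundle of $\mathcal F$ is $\iota(\mathcal R_m)$. ∎

## 4. Rigidifying the MRC base

**Theorem 15.** *Let $(X/S,L)$ be any polarized family and $\Sigma\subset S$ a finite set. After a reduction and after shrinking $W$, there are a closed subscheme $Z\subset\mathbb P^N\times S$, flat over $S$ with integral fibers, and an open $S$-immersion $W\hookrightarrow Z$.*

*Proof.* If $k=0$, take $Z=S$. Otherwise we use Section 3 twice. Call an arc *general* if it meets every $S_m$. By (14), all general arcs at $s\in\Sigma$ give the same ring $R^s=\bigoplus_m R^\gamma_m$. Set $Y_s=\operatorname{Proj}R^s$.

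*Step 1: a flat model.* Choose $m$ such that $R_m^s$ generates $\bigoplus_iR^s_{im}$ for every $s\in\Sigma$. Let $Z$ be the closure of the image of $W\dashrightarrow\mathbb P(\mathcal R_m)$. By Nakayama's lemma, its homogeneous coordinate ring over $\mathcal O_{S,s}$ is $\bigoplus_i(\mathcal R_{im})_s$, which is free by (14). So $Z$ is flat along its fiber over $s$, and this fiber is $Y_s$.

The map $W\dashrightarrow Z$ is birational, since $N$ is big on the generic fiber. By (13.1) and flatness, it is étale at the generic point of $W_s$, hence an open immersion there. After shrinking $S$ and $W$, we may assume that $Z\to S$ is flat with integral fibers and that $W$ is open in $Z$. It remains to trivialize $\mathbb P(\mathcal R_m)$.

*Step 2: stable pairs.* Start Section 3 again, with $\mathcal G:=\mathcal R_m$ and the new immersion $W\to\mathbb P(\mathcal G)$. The symbols $e$, $R^s$ and $Y_s$ now refer to these data. We have gained that *every* nonzero $\sigma\in\mathcal G\otimes k(s)$ is nonzero on $W_s$.

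Put $P=|\mathcal G|$. A general point $(t,\sigma)\in P$ gives a klt pair of log general type, consisting of a smooth compactification of $W_t$ and $\frac1e\operatorname{div}\sigma$. Its ample model is a stable pair. Stable pairs $(Y,\frac1eD)$ of given dimension and volume have a projective coarse moduli space $\mathbf M$; see [Kol23, Thm. 8.2] and [KP17]. We obtain a rational map $g:P\dashrightarrow\mathbf M$.

Fix $(s,\sigma)\in P$ with $s\in\Sigma$. Every point of the graph of $g$ over $(s,\sigma)$ is a limit along an arc in $P$ that passes through a very general point. Such an arc projects to a general arc in $S$. By (13.2), the limit is a pair $(Y_s,\frac1e\Delta_\sigma)$. For divisible $m$, the divisor $m\Delta_\sigma$ is the polar divisor of the space of forms $\sigma^{-m}R^s_m$. The limit thus depends only on $(s,\sigma)$. Since $P$ is normal, $g$ is a morphism over a neighborhood of $\Sigma$.

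The same description shows that $\Delta_{\sigma'}=\Delta_\sigma+\operatorname{div}(\sigma'/\sigma)$. So the divisors $\Delta_\sigma$, for $\sigma\in P_s$, are distinct and linearly equivalent. An isomorphism between two of the pairs is an automorphism of $Y_s$ preserving the linear equivalence class of the ample divisor $eK_{Y_s}+\Delta_\sigma$. These automorphisms form a linear algebraic group, which is finite since $Y_s$ is not uniruled. Hence $g$ is nonconstant on $P_s$, and (7) applies. ∎

## 5. Rigidifying the fibers

We now construct the morphism $\varphi$ required by (9).

**Lemma 16.** *Let $\mathcal M$ be an algebraic stack of finite type with affine diagonal, having a quasi-projective good moduli space. Let $\mathcal V$ be a vector bundle on $\mathcal M$. There are an open substack $|\mathcal V|^{ss}\subset|\mathcal V|$ and a morphism $q:|\mathcal V|^{ss}\to\mathbb P^M$ with the following properties. Let $K\supset\mathbb C$ be a field, let $x\in\mathcal M(K)$ be closed in $\mathcal M_{\bar K}$, and put $G=\operatorname{Aut}(x)$.*

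(16.1) *On the fiber $|\mathcal V_x|$, the map $q$ is the GIT quotient by $G$, followed by an embedding.*

(16.2) *Assume that $G$ contains no $\mathbb G_m$ over $K$. Then $q$ is defined at every $K$-point of $|\mathcal V_x|$, and two $K$-points with the same image lie in the same $G(\bar K)$-orbit.*

*Proof.* Let $\nu$ be the map to the good moduli space. The algebra $\bigoplus_i\nu_*\operatorname{Sym}^i\mathcal V^*$ is finitely generated [Alp13, 4.14 and 4.16], so its Proj is quasi-projective. Let $q$ be the natural map to this Proj, followed by an embedding. The group $G$ is reductive, $BG$ is a closed substack, and $\nu_*$ is exact. Hence every invariant on $\mathcal V_x$ lifts to this algebra, proving (16.1).

If the orbit of a $K$-rational vector is not closed, then the vector has a limit outside its orbit under a 1-parameter subgroup defined over $K$ [Kem78, 4.2 and 4.3]. So in (16.2) all $K$-rational vectors have closed orbits. Invariants separate closed orbits, and the claim follows. ∎

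**17** (Families of rational surfaces). Assume that $r=2$. We claim that there is a fiberwise birational $W$-morphism $X^0\to F$, with $F$ smooth and projective over $W$, such that one of the following holds.

(17.1) The fibers of $F\to W$ are del Pezzo surfaces.

(17.2) There is a factorization $F\to C\to W$, where $C\to W$ is a smooth family of rational curves, $F\to C$ is a conic bundle, and its discriminant $\Delta\subset C$ is finite and étale over $W$.

Indeed, let $t(w)$ be the least number such that $K+tL$ is nef on $X^0_w$. Divisible multiples of $K+t(w)L$ are free and have no higher cohomology, so they stay free on nearby fibers. Also, $K+t(w)L$ has degree 0 on an extremal smooth rational curve, and this curve deforms to the nearby fibers. Thus $t(w)$ is constant, and $K+tL$ defines a contraction over $W$ that commutes with base change.

If the contraction is birational, it contracts disjoint $(-1)$-curves in each fiber, and we repeat the argument on the image. Otherwise we are in case (17.1) or (17.2). In the latter case, the discriminant is reduced on each fiber because $F_w$ is smooth.

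**Lemma 18.** *Let $F\to C$ be a smooth conic bundle surface over a field $K\supset \mathbb C$, with $C$ of genus 0 and discriminant $\Delta$. If $\operatorname{Aut}(C,\Delta)$ contains $\mathbb G_m$ over $K$, then $F$ is ruled over $K$.*

*Proof.* We can write $C=\mathbb P^1_z$ with $\Delta\subset\{0,\infty\}$. Let $\alpha\in\operatorname{Br}K(z)$ be the class of the generic fiber and $a\in K^*/K^{*2}$ its residue at 0. Then $\alpha-(a,z)$ is unramified on $\mathbb A^1$, so it is a constant $\beta\in\operatorname{Br}K$ [GS06, §6.4].

If $a$ is a square, then $F$ is birational to the product of a conic and $\mathbb P^1$. Otherwise the fiber over 0 is a pair of lines defined over $K(\sqrt a)$. By Hensel's lemma, $\alpha$ splits over $K(\sqrt a)((z))$. So $\beta$ splits over $K(\sqrt a)$, that is, $\beta=(a,b)$ for some $b$. Then $\alpha=(a,bz)$, and $F$ is birational to the rational surface $x^2-ay^2=bz$. ∎

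**19** (Proof of Theorem 1). We may assume that $\dim X_s\geq1$ and, by (15), that $W\subset Z\subset\mathbb P^N\times S$. Put $P=|f_*L^d|$ for $d\gg1$. For $p\in P_s$, let $D_p\subset X_s$ be the corresponding divisor. By (6), we need to trivialize $P$.

If $r=0$, then $W=X^0$. Apply (8) over $P$ to the universal divisor on $W\times_SP$. The Chow form maps $P$ to a fixed projective space and is nonconstant on the fibers. So (7) applies.

Let $r\geq1$. For $s\in\Sigma$, write $K=\mathbb C(W_s)$ and let $\eta_s$ be the generic point of $W_s$. If $r=2$, take $X^0\to F$ as in (17); otherwise put $F=X^0$. By (4), the fiber $F_{\eta_s}$ is not ruled over $K$, so its automorphism group contains neither $\mathbb G_a$ nor $\mathbb G_m$ over $K$.

*Case 1: we are not in the situation* (17.2). Then $F_{\eta_s}$ is geometrically a K-polystable Fano manifold. For $r=1$ this is clear, and for $r\geq3$ it is the assumption (1.2). For $r=2$, the automorphism group has trivial unipotent radical, and a del Pezzo surface with reductive automorphism group is K-polystable by [Tia90] and [Ber16].

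Let $\mathcal M$ be the stack of K-semistable Fano varieties of the given dimension and volume. It is of finite type, has affine diagonal and has a projective good moduli space. Its closed points are the K-polystable varieties, and K-semistability is an open condition. For all of this, see [Xu25]. After shrinking $W$, the family $F$ gives a morphism $W\to\mathcal M$.

Embed the members of $\mathcal M$ by a fixed multiple of the anticanonical class. Let $V_0\subset W\times_SP$ be the open set of $(w,p)$ such that $X^0_w\not\subset D_p$. It contains every $(\eta_s,p)$. Apply (8) over $V_0$ to the universal divisor, restricted to the open subset of $F$ over which $X^0\to F$ is an isomorphism. We get a morphism $\operatorname{ch}:V_0\to|\mathcal V|$, where $\mathcal V$ is the vector bundle of Chow forms on $\mathcal M$.

Set $\varphi=q\circ\operatorname{ch}$, with $q$ as in (16). For $p\in P_s(\mathbb C)$, the point $\operatorname{ch}(\eta_s,p)$ is $K$-rational. So (9.1) follows from (16.2).

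Suppose that (9.2) fails for some $s$. By (16.2), all the points $\operatorname{ch}(\eta_s,p)$ lie in one geometric orbit of $G=\operatorname{Aut}(F_{\eta_s})$. The set $P_s(\mathbb C)$ is Zariski dense in $(P_s)_{\bar K}$, so the image of $(P_s)_{\bar K}$ under $\operatorname{ch}$ has dimension at most $\dim G$. On the other hand, $\operatorname{ch}$ distinguishes general members of the linear system cut on the geometric generic fiber by $|L_s^d|$. Its dimension exceeds $\dim G$ for $d\gg1$, a contradiction. So (9) applies.

*Case 2: we are in the situation* (17.2). We take invariants twice, first on the conics and then on $C$.

Let $C^0\subset C$ be the open set over which $F\to C$ is smooth and $X^0\to F$ is an isomorphism. The conic over the generic point $\zeta_s$ of $C_s$ has no rational point, since $X_s$ is not ruled. The construction of Case 1, applied to the conics over $C^0$, gives a morphism
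$$C^0\times_SP\supset V_1\xrightarrow{\ \psi\ }\mathbb P^{M_1}$$
whose domain contains every $(\zeta_s,p)$.

For $d\gg1$, the divisors $D_p$ cut on each conic a very ample linear system of dimension at least 5. Its general member is reduced, hence stable under $\operatorname{PGL}(2)$. By (16.1), we conclude:

(19.1) The image of $C_{\eta_s}\times P_s$ under $\psi$ has dimension at least 2 over $\bar K$.

Let $\delta$ be the degree of $\Delta\to W$. By (18), the group $G=\operatorname{Aut}(C_{\eta_s},\Delta_{\eta_s})$ contains no $\mathbb G_m$ over $K$. In particular $\delta\neq1$. Let $\mathcal M$ be the stack of smooth rational curves with a reduced divisor of degree $\delta$. It is the quotient by $\operatorname{PGL}(2)$ of a point if $\delta=0$, and of the complement of the discriminant hypersurface in $\mathbb P^\delta$ if $\delta\geq2$. So it has an affine good moduli space. All its points are closed, because there is only one point if $\delta\le2$, and the stabilizers are finite if $\delta\ge3$.

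Let $V_0\subset W\times_SP$ be the image of $V_1$. Apply (8) over $V_0$ to the incidence divisor of $\psi$ in $C\times\check{\mathbb P}^{M_1}$, with $C$ embedded anticanonically. Again the Chow forms lie in a vector bundle $\mathcal V$ on $\mathcal M$. Set $\varphi=q\circ\operatorname{ch}$. Then (9.1) follows from (16.2).

Suppose that (9.2) fails for some $s$. By (16.2), the maps $\psi_p:C_{\eta_s}\dashrightarrow\mathbb P^{M_1}$, for $p\in P_s(\mathbb C)$, differ only by geometric automorphisms of the source. So their images have the same closure, of dimension at most 1. Since $P_s(\mathbb C)$ is dense in $(P_s)_{\bar K}$, this contradicts (19.1). So (9) applies again. ∎

**20** (Proofs of the corollaries). In Corollary 2, the action is proper by [MM64]. So $[U/\operatorname{PGL}(N+1)]$ is a separated Deligne–Mumford stack, and it has a finite cover by a scheme $S$ [LMB00, 16.6]. Over $S$ we have a family $X$ inside a Severi–Brauer scheme $\mathcal P$. Put $L=\omega_{\mathcal P/S}^{-1}|_X$. This family is finite-to-one, since $L_s$ determines $\mathcal O_{X_s}(1)$ up to finitely many choices.

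By Theorem 1 and (6), every finite subset of $U/\operatorname{PGL}(N+1)$ has an affine neighborhood. The same then holds for its normalization. A normal variety with this property is quasi-projective [Ben13, Cor. 2].

In Corollary 3, ruledness and $r$ are birational invariants. So (3.1) implies (3.2) by Theorem 1 and [Ben13]. The converse was proved in (5). ∎

## 6. Open problems

Theorem 15 holds for all polarized families, so what is left of the general problem concerns rationally connected varieties over function fields.

**Question 21.** Does Theorem 1 hold without the assumptions (1.1) and (1.2)?

The first open case is that of non-rational, rationally connected threefolds. There the argument of (17) can end with a Fano variety that is not K-semistable, and (16) has nothing to be applied to.

**Question 22.** Are the schemes of Corollary 2 themselves quasi-projective?

Normality is used in (8), (14) and (15). It is also needed in the criterion of [Ben13].

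## References

[Alp13] J. Alper, Good moduli spaces for Artin stacks, *Ann. Inst. Fourier* 63 (2013).

[BCHM10] C. Birkar, P. Cascini, C. Hacon and J. McKernan, Existence of minimal models for varieties of log general type, *J. Amer. Math. Soc.* 23 (2010).

[BDPP13] S. Boucksom, J.-P. Demailly, M. Păun and T. Peternell, The pseudo-effective cone of a compact Kähler manifold and varieties of negative Kodaira dimension, *J. Algebraic Geom.* 22 (2013).

[Ben13] O. Benoist, Quasi-projectivity of normal varieties, *Int. Math. Res. Not.* (2013).

[Ber16] R. Berman, K-polystability of $\mathbb Q$-Fano varieties admitting Kähler–Einstein metrics, *Invent. Math.* 203 (2016).

[Bir26] C. Birkar, Functorial divisor rules and moduli of polarised varieties, arXiv:2612.25799.

[BS83] A. Białynicki-Birula and A. Sommese, Quotients by $\mathbb C^*$ and $\mathrm{SL}(2,\mathbb C)$ actions, *Trans. Amer. Math. Soc.* 279 (1983).

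[Cam95] F. Campana, Fundamental group and positivity of cotangent bundles of compact Kähler manifolds, *J. Algebraic Geom.* 4 (1995).

[Fin87] H. Finkelnberg, Small resolutions of the Segre cubic, *Indag. Math.* 49 (1987).

[GHS03] T. Graber, J. Harris and J. Starr, Families of rationally connected varieties, *J. Amer. Math. Soc.* 16 (2003).

[GS06] P. Gille and T. Szamuely, *Central Simple Algebras and Galois Cohomology*, Cambridge, 2006.

[HS05] N. Hoffmann and U. Stuhler, Moduli schemes of generically simple Azumaya modules, *Doc. Math.* 10 (2005).

[Isk96] V. Iskovskikh, Factorization of birational maps of rational surfaces from the viewpoint of Mori theory, *Russian Math. Surveys* 51 (1996).

[Jia26] X. Jiang, Quasi-projective moduli for polarized klt good minimal models, arXiv:2605.09898.

[Kaw91] Y. Kawamata, On the length of an extremal rational curve, *Invent. Math.* 105 (1991).

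[KeM97] S. Keel and S. Mori, Quotients by groupoids, *Ann. of Math.* 145 (1997).

[Kem78] G. Kempf, Instability in invariant theory, *Ann. of Math.* 108 (1978).

[KM98] J. Kollár and S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge, 1998.

[Kol96] J. Kollár, *Rational Curves on Algebraic Varieties*, Springer, 1996.

[Kol97] J. Kollár, Singularities of pairs, in *Algebraic Geometry, Santa Cruz 1995*, AMS, 1997.

[Kol06] J. Kollár, Non-quasi-projective moduli spaces, *Ann. of Math.* 164 (2006).

[Kol12] J. Kollár, Quotients by finite equivalence relations, in *Current Developments in Algebraic Geometry*, MSRI Publ. 59.

[Kol13] J. Kollár, *Singularities of the Minimal Model Program*, Cambridge, 2013.

[Kol23] J. Kollár, *Families of Varieties of General Type*, Cambridge, 2023.

[KP17] S. Kovács and Z. Patakfalvi, Projectivity of the moduli space of stable log-varieties and subadditivity of log-Kodaira dimension, *J. Amer. Math. Soc.* 30 (2017).

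[KX20] J. Kollár and C. Xu, Moduli of polarized Calabi–Yau pairs, *Acta Math. Sin.* 36 (2020).

[LMB00] G. Laumon and L. Moret-Bailly, *Champs algébriques*, Springer, 2000.

[MM64] T. Matsusaka and D. Mumford, Two fundamental theorems on deformations of polarized varieties, *Amer. J. Math.* 86 (1964).

[ST04] G. Schumacher and H. Tsuji, Quasi-projectivity of moduli spaces of polarized varieties, *Ann. of Math.* 159 (2004).

[Tia90] G. Tian, On Calabi's conjecture for complex surfaces with positive first Chern class, *Invent. Math.* 101 (1990).

[Vie95] E. Viehweg, *Quasi-projective Moduli for Polarized Manifolds*, Springer, 1995.

[Xu25] C. Xu, *K-stability of Fano Varieties*, Cambridge, 2025.
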